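\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Many thin helical vortices]{Many thin helical vortices in 3D incompressible Euler equations: the Hall--Vinen limit and the failure of concentration-cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study swirl-free helical and axisymmetric solutions of the 3D incompressible Euler equations whose vorticity is carried by many thin tubes. We prove that nearly round cores of size $\ve$ keep their shape and obey a Hamiltonian filament system as long as they stay apart. The number of cores and the length of the time interval may both be as large as $\ve^{-c}$, and the signs are arbitrary. Letting the number of tubes grow like $|\ln\ve|$, we derive from smooth Euler flows the Hall--Vinen equations of a vortex bundle with line tension. As a consequence, there are smooth Euler flows with vorticity of one sign, bounded energy and bounded vorticity mass whose weak limit is smooth and does not solve the Euler equations. Thus the weak stability in Delort's planar theorem fails both for helical and for axisymmetric flows. We also justify the helical Klein--Majda--Damodaran system, for nearly round data, on every time interval without collisions.

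\medskip
\noindent\textbf{Keywords:} Incompressible Euler equation; Helical symmetry; Vortex filaments; Mean-field limit; Concentration-cancellation.

\smallskip
\noindent\textbf{MSC:} Primary 76B47; Secondary 35Q31, 76B03
\end{abstract}

\maketitle

\section{Introduction and main results}

An ideal incompressible fluid in $D\subseteq\R^3$ obeys the Euler equations
\begin{equation}\label{euler}
\partial_t\bv+(\bv\cdot\nabla)\bv+\nabla P=0,\qquad \nabla\cdot\bv=0\ \text{ in }D,\qquad \bv\cdot\mathbf n=0\ \text{ on }\partial D.
\end{equation}
We write $\bw=\nabla\times\bv$ for the vorticity.

Formally, a vortex tube of circulation $\kappa$ and radius $\ve$ moves along its binormal, with speed $\kappa|\ln\ve|/4\pi$ times its curvature. See \cite{JS} for the history and for a conditional proof. Klein, Majda and Damodaran \cite{KMD} found the corresponding law for $N$ nearly parallel tubes at distances of order $|\ln\ve|^{-1/2}$. For helices of pitch $h$ through the points $|\ln\ve|^{-1/2}Z_j\in\mathbb C$, in the time $\tau=|\ln\ve|t$, it reads
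\begin{equation}\label{kmd}
\frac{dZ_j}{d\tau}=\frac{\mathbf i}{4\pi}\Big(-\frac{\kappa_j}{h^2}Z_j+2\sum_{i\ne j}\kappa_i\frac{Z_j-Z_i}{|Z_j-Z_i|^2}\Big).
\end{equation}

Guerra and Musso \cite{GM} and Cao and Wan \cite{CW} constructed Euler flows realizing rigidly rotating solutions of \eqref{kmd}. Related constructions are in \cite{DDMW1,AMY}. The evolution of concentrated helical data was studied in \cite{DLM} for well separated tubes. Cao, Fan, Qin and Wan obtained \eqref{kmd} on a short time interval; see \cite[Remark 1.8]{CW}. For interacting vortex rings we refer to \cite{BCM,DDMW2,GHH}. In all these works the number of tubes is fixed.

Now suppose that there are $N\gg1$ tubes, with circulations of order $1/N$. The velocity induced by the whole bundle is of order one. It is comparable with the self-induced velocity of a single tube exactly when $N\sim|\ln\ve|$. For such a bundle, the theory of Hall and Vinen \cite{HV} and of Bekarevich and Khalatnikov \cite{BK} predicts, in the absence of friction, the averaged equations
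\begin{equation}\label{HV}
\partial_t\bv+(\bv\cdot\nabla)\bv+\nabla P=\nu\,(\bw\cdot\nabla)\frac{\bw}{|\bw|},\qquad \nabla\cdot\bv=0,\qquad \nu=\frac{\kappa|\ln\ve|}{4\pi}.
\end{equation}
The right-hand side is the tension of the vortex lines. To our knowledge, \eqref{HV} has not been derived from \eqref{euler} in any geometry where this force has an effect.

The same regime bears on a compactness question raised by DiPerna and Majda \cite{DM}. Is a weak limit of Euler flows with bounded energy and bounded vorticity mass again an Euler flow? In the plane, Delort \cite{D1} proved that it is, if the vorticity has one sign; see also \cite{Sch}. Energy may concentrate, but the concentration cancels in the equations. For axisymmetric flows with regularized vortex sheet data of one sign, Delort \cite{D2} obtained only an alternative: either the approximations converge strongly, or their limit is not a solution. We know of no earlier sequence of exact solutions, with vorticity of one sign and the two bounds above, whose limit is not a solution.

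The goal of this paper is to derive \eqref{HV} from \eqref{euler}, and thereby to produce such sequences. We work in two geometries. Each has a Killing field $\bz$, and functions on a planar domain $\Omega$ are identified with functions on $D$ that are constant along $\bz$.

\textbf{Case 1:} \emph{Helical flows in a pipe.} Here $\Omega=B_{R^*}(0)$, $D=\Omega\times\R$, $\bz=(x_2/h,-x_1/h,1)$, and
\[
K(x)=\frac1{h^2+|x|^2}\begin{pmatrix}h^2+x_2^2&-x_1x_2\\-x_1x_2&h^2+x_1^2\end{pmatrix}.
\]
We let $G$ be the Dirichlet Green's function of $-\dv(K\nabla\cdot)$, and $D_0$ one period of the pipe.

\textbf{Case 2:} \emph{Axisymmetric flows in $\R^3$.} Here $D=D_0=\R^3$, $\bz=r\mathbf e_\theta$, $x=(z,r^2/2)$, $\Omega=\{x_2>0\}$, $K=\operatorname{diag}(r^{-2},1)$, and
\[
G(x,x')=\frac{rr'}{2\pi}\int_0^\pi\frac{\cos\theta\,d\theta}{\big((z-z')^2+r^2+r'^2-2rr'\cos\theta\big)^{1/2}}.
\]

In both cases $|\bz|=(\det K)^{-1/2}$. Put $(\xi_1,\xi_2)^\perp=(\xi_2,-\xi_1)$. To a function $\omega$ on $\Omega$ we associate
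\begin{equation}\label{fields}
\psi=G\omega=\int_\Omega G(\cdot,y)\omega(y)\,dy,\qquad \bv=\frac{\nabla\psi\times\bz}{|\bz|^2},\qquad \bw=\nabla\times\bv=\omega\bz .
\end{equation}
For these fields, \eqref{euler} is equivalent to
\begin{equation}\label{2D}
\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \psi=G\omega,
\end{equation}
and data in $C_c^\infty(\Omega)$ give global smooth solutions \cite{Du,ET,UY}. Since $(\bz\cdot\nabla)\bz=-|\bz|\nabla|\bz|$, the force in \eqref{HV} equals $-\nu\omega\nabla|\bz|$ when $\omega\ge0$. Taking the curl, we see that \eqref{HV} is the case of constant $\nu$ of the system
\begin{equation}\label{limit}
\partial_t\omega+\dv(\omega U)=0,\qquad \partial_t\nu+U\cdot\nabla\nu=0,\qquad U=\nabla^\perp G\omega+\nu\nabla^\perp|\bz| .
\end{equation}
For constant $\nu$ this is \eqref{2D} with an added smooth, steady, divergence-free drift. The usual iteration then gives a smooth compactly supported solution on some time interval. In Case 1 the drift is tangent to $\partial\Omega$, and the proof for \eqref{2D} gives a global solution. We have

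\begin{theorem}\label{thmA}
In Case 1 or Case 2, let $(\omega,\nu)$ be a smooth solution of \eqref{limit} on $[0,T]$. Assume that $\omega\ge0$ is nonzero and compactly supported in $[0,T]\times\Omega$, and that $\nu(0)\ge c_0\,\omega(0)$ for some $c_0>0$. Let $\bv,\bw$ be given by \eqref{fields}. Then there are global smooth solutions $\bv_n$ of \eqref{euler}, with vorticities $\bw_n=\omega_n\bz$ and $\omega_n\ge0$, such that for every $t\in[0,T]$:
\begin{enumerate}
\item $\omega_n(t)$ is supported in at most $Cn^2$ disjoint discs of radius $e^{-cn^2}$, which lie in a fixed compact subset of $\Omega$;
\item $\omega_n(t)\rightharpoonup\omega(t)$ as measures and $\bv_n(t)\rightharpoonup\bv(t)$ weakly in $L^2(D_0)$;
\item $\displaystyle\lim_{n\to\infty}\frac12\int_{D_0}|\bv_n(t)|^2=\frac12\int_{D_0}|\bv(t)|^2+\int_{D_0}\nu|\bw(t)|$.
\end{enumerate}
In particular, the conclusion holds for every such solution of the Hall--Vinen equations \eqref{HV}, with any constant $\nu>0$.
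\end{theorem}

\begin{remark}
The initial data are explicit, see \eqref{lattice}, and there is no restriction on $T$. The circulations of the tubes vary with $\omega(0)$, and their radii are chosen to produce the given tension. If $\nu(0)$ is a multiple of $\omega(0)$, all the radii are equal. The closest earlier result is due to M\'enard \cite{Men}. He obtained a drift of the same kind in the mean-field limit of the point vortex system for the lake equations. His starting point is a system of ordinary differential equations, whereas the $\bv_n$ solve \eqref{euler} exactly.
\end{remark}

Theorem \ref{thmA} answers the compactness question in the negative.

\begin{theorem}\label{thmB}
Let $\omega_0\in C_c^\infty(\Omega)$ be nonnegative and nonzero. In Case 1 assume also that $\omega_0$ is not radial. Then there are $T>0$ and smooth solutions $\bv_n$ of \eqref{euler}, with vorticities $\bw_n=\omega_n\bz$, such that
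\[
\omega_n\ge0,\qquad \sup_n\sup_{0\le t\le T}\big(\|\bv_n(t)\|_{L^2(D_0)}+\|\bw_n(t)\|_{L^1(D_0)}\big)<\infty,\qquad \omega_n(0)\rightharpoonup\omega_0 ,
\]
and the supports of the $\omega_n(t)$ lie in a fixed compact subset of $\Omega$. The $\bv_n$ converge weakly to a smooth field which is not a distributional solution of \eqref{euler} on $(0,T)$.
\end{theorem}

\begin{remark}
The initial velocities converge weakly, and not strongly, in $L^2$. This is all that Delort's planar compactness argument requires, so that argument has no helical or axisymmetric counterpart. Theorem \ref{thmB} does not decide whether an energy defect can arise from strongly convergent data. Nor does it decide the existence problem for axisymmetric vortex sheets.
\end{remark}

The thin cores that we use are described as follows. Put
\begin{equation}\label{gab}
g=\sqrt{\det K}\,K^{-1},\qquad |\xi|_p^2=g(p)\xi\cdot\xi,\qquad a=\frac1{2\pi\sqrt{\det K}}=\frac{|\bz|}{2\pi},
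\end{equation}
so that $\det g=1$. For a probability density $f$, with symmetric decreasing rearrangement $f^*$, let
\[
\ell(f,p)=\iint\ln\frac1{|x-y|_p}f(x)f(y)\,dxdy,\qquad \Lambda(f)=\iint\ln\frac1{|x-y|}f^*(x)f^*(y)\,dxdy .
\]
By Riesz's rearrangement inequality, $\ell(f,p)\le\Lambda(f)$. We call a smooth probability density $f$ an \emph{$(\ve,\delta,M)$-core at $p$} if
\begin{equation}\label{core}
|\{f>0\}|\le\pi\ve^2,\qquad f\le M\ve^{-2},\qquad \supp f\subset B_{\delta^4}(p),\qquad \Lambda(f)-\ell(f,p)\le\delta^4 .
\end{equation}
The last condition says that the core is nearly round in the metric $g(p)$. The basic example is
\begin{equation}\label{profile}
f_{\ve,p}(x)=\ve^{-2}F\big(\ve^{-1}g(p)^{1/2}(x-p)\big),
\end{equation}
where $F\in C_c^\infty(B_1(0))$ is a fixed radial nonincreasing probability density. For it, $\ell(f_{\ve,p},p)=\Lambda(f_{\ve,p})=|\ln\ve|+\mathrm{const}$.

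For a fixed number of nearly parallel tubes we obtain the following.

\begin{theorem}\label{thmC}
In Case 1, fix $N$, $M_1$, nonzero $\kappa_1,\dots,\kappa_N$, and distinct points $Z_1^0,\dots,Z_N^0$. For each small $\ve$, let $\omega_\ve$ solve \eqref{2D} with data $\sum_j\kappa_jf_j$, where $f_j$ is any $(\ve,\ve^{1/5},M_1)$-core at $|\ln\ve|^{-1/2}Z_j^0$. Then there are curves $X_j^\ve$ such that
\[
\supp\omega_\ve(t)\subset\bigcup_jB_{\ve^{1/5}}(X_j^\ve(t))
\]
on the following time intervals.
\begin{enumerate}
\item On $[0,\tau_0/|\ln\ve|]$, if the solution of \eqref{kmd} with data $Z^0$ has no collision on $[0,\tau_0]$. Moreover $|\ln\ve|^{1/2}X_j^\ve(\tau/|\ln\ve|)\to Z_j(\tau)$ uniformly on $[0,\tau_0]$.
\item On $[0,\ve^{-c}]$, with an absolute constant $c>0$, if all $\kappa_j$ are positive. Moreover, on this interval $|X_j^\ve|\le C|\ln\ve|^{-1/2}$ and $|X_i^\ve-X_j^\ve|\ge C^{-1}|\ln\ve|^{-1/2}$ for $i\ne j$.
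\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thmC} applies to every solution of \eqref{kmd}, and it localizes the support itself. On the other hand, it requires nearly round cores, which \cite{DLM,BCM} do not. For more general data the support of even one vortex ring can spread \cite{GJZ}. All our results concern flows with symmetry.
\end{remark}

These theorems rest on one statement about \eqref{2D}. Let $K$ be any smooth, symmetric, positive definite matrix field on a planar domain $\Omega$. Let $G$ be symmetric, smooth off the diagonal, and satisfy $-\dv(K\nabla G(\cdot,y))=\delta_y$. Solutions of \eqref{2D} stay smooth while their support remains in a compact set. Define $g$ and $a$ by \eqref{gab}, and let
\[
b(x)=\lim_{y\to x}\big(G(x,y)+a(x)\ln|x-y|_x\big).
\]
Given numbers $\kappa_j$ and $\Lambda_j$, we introduce
\begin{align}
H(X)&=\sum_{i\ne j}\kappa_i\kappa_jG(X_i,X_j)+\sum_j\kappa_j^2(\Lambda_ja+b)(X_j),\label{ham}\\
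V_j(X)&=\frac1{2\kappa_j}\nabla_{X_j}^\perp H=\sum_{i\ne j}\kappa_i\nabla_x^\perp G(X_j,X_i)+\frac{\kappa_j}2\nabla^\perp(\Lambda_ja+b)(X_j).\label{Vj}
\end{align}

\begin{theorem}\label{thm0}
There is an absolute constant $\gamma$ with the following property. Let $\Omega'\subset\Omega$ be compact, $M\ge M_0(G,\Omega')$, $\delta\le M^{-\gamma}$ and $N\le M$. For $j=1,\dots,N$, let
\[
M^{-1}\le|\kappa_j|\le M,\qquad e^{-M}\le\ve_j\le\delta^4,
\]
and let $f_j$ be an $(\ve_j,\delta,M)$-core at $p_j\in\Omega'$. Assume that the $p_j$ are at distance at least $2/M$ from each other and from $\partial\Omega'$. Put $\Lambda_j=\Lambda(f_j)$. Let $\omega=\sum_j\kappa_jf_j(t)$ solve \eqref{2D}, where $f_j(t)$ is $f_j$ transported by the flow.

Then there are $T_*\in(0,M]$ and $C^1$ curves $X_j:[0,T_*]\to\Omega'$, with $|X_j(0)-p_j|\le2\delta^4$, such that on $[0,T_*]$:
\begin{enumerate}
\item $\supp f_j(t)\subset B_\delta(X_j(t))$ and $\Lambda_j-\ell(f_j(t),X_j(t))\le\delta^3$;
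\item $|\dot X_j-V_j(X)|\le\delta^3$ and $\big|\int\psi\omega-H(X)\big|\le\delta^3$;
\item $|X_i-X_j|\ge1/M$ for $i\ne j$.
\end{enumerate}
If $T_*<M$, then at time $T_*$ either some $X_j$ lies on $\partial\Omega'$ or equality holds in (3) for some pair.
\end{theorem}

The essential feature is that every loss is polynomial in $M$. The number of cores, the time and the strain exerted by neighbours never enter through a Gronwall factor. The cores in Theorem \ref{thmA} are exponentially thin, so such losses are harmless.

The proof has three steps. First we correct the center of mass of a core by its second moments. This removes from its velocity the term that depends on the anisotropy of the core. Next we show that the energy $\ell$ of each individual core is an adiabatic invariant, up to the mean distance $m$ between two of its particles. Riesz's inequality gives $m\le C\ve+C\delta(\Lambda-\ell)$, and the small factor $\delta$ closes the estimate. Finally we confine the support by level sets of the stream function in a frame that moves and deforms with the core.

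Several ingredients are known. The symmetrization of the nonlinear term is that of \cite{D1,Sch}. Energy and rearrangement were used to keep a core concentrated in \cite{BeCM,DVS}. Meyer \cite{Mey} used the energy deficit of nearly circular cores to obtain long confinement times in the plane, where there is no self-induction. The iteration in section 4 is adapted from Marchioro and Pulvirenti \cite{MP}. Section 5 adapts the convergence proof for the point vortex method by Goodman, Hou and Lowengrub \cite{GHL}.

The paper is organized as follows. In section 2 we expand Green's function and define the centers. In section 3 we prove the energy estimate. In section 4 we confine the supports and prove Theorem \ref{thm0}. Section 5 treats the filament system with many filaments. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in section 6. Two classical auxiliary facts are proved in the Appendix.

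\section{Green's function and centers of the cores}

In sections 2--4, $C$ and $O(\cdot)$ depend only on $G$ and on a fixed compact neighbourhood of $\Omega'$.

\subsection{Expansion of Green's function}
We use Hadamard's expansion in the following form. A proof is recalled in the Appendix; compare \cite[Lemma 2.2]{CW}.

\begin{lemma}\label{green}
Near the diagonal,
\[
G(x,y)=-\tfrac12A(x,y)\ln q(x,y)+B(x,y),\qquad q(x,y)=Q(x,y)(x-y)\cdot(x-y).
\]
Here $A$ and the symmetric matrix $Q$ are smooth, $B$ is of class $C^6$, and all three are symmetric in $(x,y)$. Moreover $A(x,x)=a(x)$, $Q(x,x)=g(x)$ and $B(x,x)=b(x)$.
\end{lemma}

In particular, on compact sets,
\begin{equation}\label{Gder}
|\nabla^kG(x,y)|\le C|x-y|^{-k},\qquad 1\le k\le6 .
\end{equation}
For a vector field $v$, put $\DD_v=v(x)\cdot\nabla_x+v(y)\cdot\nabla_y$. Let $f$ be bounded with compact support and let $v=\nabla^\perp\varphi$. The symmetry of $G$ gives
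\begin{equation}\label{sym}
\int\nabla\varphi\cdot\nabla^\perp(Gf)\,f\,dx=-\frac12\iint\DD_vG\;f(x)f(y)\,dxdy .
\end{equation}
By Lemma \ref{green},
\begin{equation}\label{DG}
\begin{split}
\DD_vG&=-\tfrac12(\DD_vA)\ln q-\tfrac12A\,\frac{\DD_vq}{q}+\DD_vB,\\
\DD_vq&=(\DD_vQ)(x-y)\cdot(x-y)+2Q(x-y)\cdot(v(x)-v(y)).
\end{split}
\end{equation}
Hence, for $x,y$ in a small disc $\mathcal B$,
\begin{equation}\label{DGbound}
|\DD_vG(x,y)|\le C\|v\|_{C^1(\mathcal B)}\big(1+\big|\ln|x-y|\big|\big).
\end{equation}

\subsection{The corrected center}
In general, the quotient $\DD_vq/q$ in \eqref{DG} depends at leading order on the direction of $x-y$. We choose test functions for which this dependence disappears.

Let $e_1,e_2$ be the standard basis, and for $c\in\Omega$ put
\begin{equation}\label{vk}
v^k(c,x)=e_k^\perp-\tfrac12\,g(c)^{-1}(e_k^\perp\cdot\nabla g)(c)\,(x-c),\qquad k=1,2 .
\end{equation}
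Since $\det g=1$, the matrix in \eqref{vk} has trace zero. So $v^k=\nabla_x^\perp\varphi^k$ for a unique polynomial of the form
\[
\varphi^k(c,x)=x_k+\tfrac12P^k(c)(x-c)\cdot(x-c),
\]
where $P^k$ is a symmetric matrix depending smoothly on $c$. The \emph{center} $X$ of a probability density $f$ is defined by
\begin{equation}\label{center}
c=\int xf\,dx,\qquad X\cdot e_k=\int\varphi^k(c,x)f(x)\,dx .
\end{equation}

\begin{lemma}\label{frozen}
Let $x,y$ be close to $c$, and put $E=(|x-c|+|y-c|)(1+|\ln|x-y||)$. Then
\begin{align*}
G(x,y)&=a(c)\ln\frac1{|x-y|_c}+b(c)+O(E),\\
\DD_{v^k(c,\cdot)}G(x,y)&=e_k^\perp\cdot\Big(\nabla a(c)\ln\frac1{|x-y|_c}+\nabla b(c)\Big)+O(E).
\end{align*}
\end{lemma}

\begin{proof}
Let $d=|x-c|+|y-c|$. Then $\frac12\ln q=\ln|x-y|_c+O(d)$, which gives the first formula. For $v=v^k(c,\cdot)$, the functions $\DD_vA$, $\DD_vB$, $\DD_vQ$ differ by $O(d)$ from $e_k^\perp\cdot\nabla a(c)$, $e_k^\perp\cdot\nabla b(c)$, $e_k^\perp\cdot\nabla g(c)$ respectively. By \eqref{vk},
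\[
2g(c)(x-y)\cdot(v(x)-v(y))=-(e_k^\perp\cdot\nabla g)(c)(x-y)\cdot(x-y).
\]
Thus the two leading terms of $\DD_vq$ cancel, and $\DD_vq/q=O(d)$. The second formula now follows from \eqref{DG}.
\end{proof}

\section{The energy estimate: shape and motion of the cores}

In this section and the next we assume the hypotheses of Theorem \ref{thm0}. Let $c_j(t)$ and $X_j(t)$ be given by \eqref{center} with $f=f_j(t)$. Then $|X_j(0)-p_j|\le2\delta^4$. Let $T_*$ be the largest time in $(0,M]$ such that on $[0,T_*]$
\begin{equation}\label{boot}
X_j\in\Omega',\qquad |X_i-X_j|\ge M^{-1}\ \ (i\ne j),\qquad \supp f_j(t)\subset \mathcal B_j:=\overline{B_\delta(X_j(t))}.
\end{equation}
All the estimates below hold on $[0,T_*]$.

We write $\OO(y)$ for a quantity bounded by $M^{k}y$, where $k$ is an absolute constant and $M\ge M_0$. Only finitely many exponents $k$ occur. We take $\gamma$ so large that every factor $M^k$ is much smaller than $\delta^{-1/2}$. Note that $|\ln\ve_j|\le M$ and $|\ln\delta|\le M/4$.

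We set
\[
\Psi_j=\sum_{i\ne j}\kappa_iGf_i,\qquad \ell_j=\ell(f_j(t),X_j(t)),\qquad m_j=\iint|x-y|f_j(x)f_j(y)\,dxdy .
\]
The velocity is $u=\nabla^\perp(\kappa_jGf_j+\Psi_j)$ for each $j$. It is divergence free, so $f_j(t)$ is a rearrangement of $f_j(0)$. From \eqref{center} and \eqref{boot},
\begin{equation}\label{moments}
\int|x-c_j|f_j\le m_j,\qquad |X_j-c_j|\le C\delta m_j,\qquad \int|x-X_j|f_j\le2m_j .
\end{equation}

\begin{lemma}\label{rough}
\begin{enumerate}
\item If $0\le\tilde f\le f_j(t)$ and $x\in \mathcal B_j$, then
\[
\int\big(1+\big|\ln|x-y|\big|\big)\tilde f(y)\,dy=\OO\Big(\delta^4+\int\tilde f\Big).
\]
Also $\ell_j=\OO(1)$ and $\Lambda_j=\OO(1)$.
\item For a time-independent $\varphi$, we have $\frac d{dt}\int\varphi f_j=\OO(\|\varphi\|_{C^2(\mathcal B_j)})$.
\item $\Psi_j$ and $\partial_t\Psi_j$ are $\OO(1)$ in $C^2(\mathcal B_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
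(1) Split the integral at $|x-y|=\ve_j\delta^2$. Outside this distance the logarithm is at most $2M$. Inside, use $\tilde f\le M\ve_j^{-2}$. The same argument applies to $f_j^*$.

The discs $\mathcal B_i$ are at distance at least $1/(2M)$ from each other, so \eqref{Gder} gives the bound on $\Psi_j$ in (3). Then (2) follows from $\frac d{dt}\int\varphi f_j=\int\nabla\varphi\cdot u\,f_j$, together with \eqref{sym}, \eqref{DGbound} and (1). For the bound on $\partial_t\Psi_j$, apply (2) to $f_i$, $i\ne j$, with $\varphi=\nabla_x^kG(x,\cdot)$, $k\le2$ and $x\in \mathcal B_j$.
\end{proof}

\begin{lemma}\label{riesz}
We have $m_j\le C\ve_j+C\delta(\Lambda_j-\ell_j)$.
\end{lemma}

\begin{proof}
Let $\pi(s)$ be the $f_j\otimes f_j$-measure of $\{|x-y|_{X_j}<s\}$. Let $\pi^*(s)$ be the $f_j^*\otimes f_j^*$-measure of $\{|x-y|<s\}$. Since $\det g=1$, Riesz's inequality \cite[Theorem 3.7]{LL} gives $\pi\le\pi^*$. Also $\pi^*(s)=1$ for $s>2\ve_j$. Hence
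\[
\Lambda_j-\ell_j=\int_0^\infty\big(\pi^*(s)-\pi(s)\big)\frac{ds}s\ge(\ln2)\big(1-\pi(4\ve_j)\big).
\]
On the other hand, $m_j\le C\ve_j+2\delta(1-\pi(4\ve_j))$ by \eqref{boot}.
\end{proof}

\begin{proposition}\label{motion}
We have
\begin{align}
\iint Gf_jf_j&=(\ell_ja+b)(X_j)+\OO(m_j),\label{selfE}\\
\dot X_j&=\nabla^\perp\Psi_j(X_j)+\frac{\kappa_j}2\big(\ell_j\nabla^\perp a+\nabla^\perp b\big)(X_j)+\OO(m_j).\label{Xdot}
\end{align}
\end{proposition}

\begin{proof}
We drop the index $j$. By Lemma \ref{rough}(1) and \eqref{moments}, the error $E$ of Lemma \ref{frozen} satisfies $\iint Eff=\OO(m)$. Also $\ell(f,c)=\ell(f,X)+O(|X-c|)$, so $c$ may be replaced by $X$ at the cost of $\OO(m)$. This proves \eqref{selfE}.

Differentiating \eqref{center}, we get
\[
\dot X\cdot e_k=\int\nabla_x\varphi^k\cdot\nabla^\perp\Psi\,f+\kappa\int\nabla_x\varphi^k\cdot\nabla^\perp(Gf)\,f+\dot c\cdot\int\nabla_c\varphi^k\,f .
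\]
The first term is $e_k\cdot\nabla^\perp\Psi(X)+\OO(m)$. The last is $\OO(m)$, because $\dot c=\OO(1)$ by Lemma \ref{rough}(2) and $\nabla_c\varphi^k=O(|x-c|)$. By \eqref{sym} and Lemma \ref{frozen}, the middle term is
\[
-\frac\kappa2\,e_k^\perp\cdot(\ell\nabla a+\nabla b)(X)+\OO(m).
\]
Since $-e_k^\perp\cdot\xi=e_k\cdot\xi^\perp$, this gives \eqref{Xdot}.
\end{proof}

We can now close the estimate for each core separately.

\begin{proposition}\label{energy}
On $[0,T_*]$,
\begin{gather}
m_j\le C\delta^4,\qquad \Lambda_j-\ell_j=\OO(\delta^4),\label{E1}\\
\dot X_j=\nabla^\perp\Psi_j(X_j)+\frac{\kappa_j}2\nabla^\perp(\Lambda_ja+b)(X_j)+\OO(\delta^4).\label{E2}
\end{gather}
\end{proposition}

\begin{proof}
Again we drop the index. Put
\[
J(t)=\kappa\iint Gff+2\int\big(\Psi-\Psi(X)\big)f,
\]
and define a $C^1$ function $\lambda(t)$ by $J=\kappa\big(\lambda a(X)+b(X)\big)$. By \eqref{selfE} and \eqref{moments},
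\begin{equation}\label{lamell}
\lambda=\ell+\OO(m).
\end{equation}
The velocity $u$ is orthogonal to $\nabla(\kappa Gf+\Psi)$. So the transport terms cancel in $\dot J$, and
\[
\dot J=2\int\big(\partial_t\Psi-(\partial_t\Psi)(X)\big)f-2\nabla\Psi(X)\cdot\dot X=-2\nabla\Psi(X)\cdot\dot X+\OO(m).
\]
Comparing this with the derivative of $\kappa(\lambda a(X)+b(X))$, we find
\[
\kappa\,a(X)\dot\lambda=-2\,\sigma\cdot\dot X+\OO(m),\qquad \sigma:=\nabla\Psi(X)+\frac\kappa2(\lambda\nabla a+\nabla b)(X).
\]
Here $\sigma=\OO(1)$, and $\dot X=\sigma^\perp+\OO(m)$ by \eqref{Xdot} and \eqref{lamell}. Therefore $\dot\lambda=\OO(m)$.

Let $\bar m=\sup_{[0,T_*]}m$. At time zero, $\Lambda-\ell\le C\delta^4$ by \eqref{core} and $|X(0)-p|\le2\delta^4$. Since $T_*\le M$, we obtain from \eqref{lamell}
\[
\Lambda-\ell(t)\le C\delta^4+\OO(\bar m).
\]
Lemma \ref{riesz} then gives $\bar m\le C\delta^4+\OO(\delta\bar m)$. The last term can be absorbed, which proves \eqref{E1}. Finally \eqref{E2} follows from \eqref{Xdot} and \eqref{E1}.
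\end{proof}

\section{The confinement estimate and proof of Theorem \ref{thm0}}

We fix one core and drop its index. We write $\xi=x-X(t)$ and consider $0<|\xi|\le\delta$.

\subsection{The relative stream function}
Put
\[
s(t)=\nabla\Psi(X)+\frac\kappa2\nabla(\Lambda a+b)(X),\qquad \Phi(t,x)=\sum_{k=1}^2s_k\big(\varphi^k(X,x)-X\cdot e_k\big).
\]
By Lemma \ref{rough} and \eqref{E2}, $|s|+|\dot s|=\OO(1)$ and $\dot X=s^\perp+\OO(\delta^4)$. By \eqref{vk}, the field $v=\nabla^\perp\Phi$ is
\begin{equation}\label{frame}
v=s^\perp-\tfrac12\,g(X)^{-1}(s^\perp\cdot\nabla g)(X)\,\xi .
\end{equation}
It is the velocity of a frame which follows the center and the metric $g(X)$. Define
\[
\Theta(t,x)=\ln\frac M\delta-\frac1{a(X)}\Big(G(x,X)-b(X)+\frac{\Psi(x)-\Psi(X)-\Phi(x)}\kappa\Big).
\]
Let $f^{\rm out}$ be the restriction of $f$ to $\{|\xi|\ge\delta M^{-2}\}$. By \eqref{moments} and \eqref{E1},
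\begin{equation}\label{outmass}
\int f^{\rm out}=\OO(\delta^3).
\end{equation}

\begin{lemma}\label{theta}
We have $\Theta=\ln(M|\xi|/\delta)+O(1)$. For $|\xi|\ge\delta M^{-2}$ we have $\nabla\Theta=\OO(\delta^{-1})$ and $\nabla^2\Theta=\OO(\delta^{-2})$. On the set $\{0\le\Theta\le4\}$,
\begin{equation}\label{Thetadot}
(\partial_t+u\cdot\nabla)\Theta=\kappa\,\nabla\Theta\cdot\nabla^\perp(Gf^{\rm out})+\OO(\delta).
\end{equation}
\end{lemma}

\begin{proof}
Write $\Theta=\ln(M|\xi|_X/\delta)+\vartheta(t,\xi)$, so that
\[
-a(X)\vartheta=\big[G(X+\xi,X)-b(X)+a(X)\ln|\xi|_X\big]+\kappa^{-1}\big[\Psi(X+\xi)-\Psi(X)-\Phi\big].
\]
By Lemma \ref{green}, the first bracket and its $X$-derivative are $O(|\xi||\ln|\xi||)$. Its first and second $\xi$-derivatives are $O(|\ln|\xi||)$ and $O(|\xi|^{-1})$. The second bracket and its time derivative at fixed $\xi$ are $\OO(|\xi|)$, and its first two $\xi$-derivatives are $\OO(1)$. Thus
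\[
|\vartheta|+|\partial_t\vartheta|=\OO(\delta),\qquad\text{and}\qquad \nabla\vartheta=\OO(1),\quad \nabla^2\vartheta=\OO(\delta^{-1})\quad\text{for }|\xi|\ge\delta M^{-2}.
\]
This proves the first assertions. In particular, $|\xi|$ is comparable to $\delta/M$ on $\{0\le\Theta\le4\}$. We now work on this set.

Let $u_0=\kappa\nabla_x^\perp G(x,X)+\nabla^\perp\Psi$. Then $u_0-v=-\kappa a(X)\nabla^\perp\Theta$. Hence, in the variables $(t,\xi)$,
\[
(\partial_t+u_0\cdot\nabla)\Theta=\partial_t\big|_\xi\Theta+(v-\dot X)\cdot\nabla\Theta .
\]
The contribution of $\vartheta$ is $\OO(\delta)$, since $v-\dot X=\OO(\delta)$. By \eqref{frame}, the contribution of $\ln|\xi|_X$ is
\[
\frac{\big((\dot X-s^\perp)\cdot\nabla g\big)\xi\cdot\xi}{2|\xi|_X^2}+\frac{(s^\perp-\dot X)\cdot g\xi}{|\xi|_X^2}=\OO(\delta^3).
\]
So $(\partial_t+u_0\cdot\nabla)\Theta=\OO(\delta)$. It remains to estimate
\begin{align*}
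u-u_0-\kappa\nabla^\perp Gf^{\rm out}={}&\kappa\int\big(\nabla_x^\perp G(x,y)-\nabla_x^\perp G(x,X)\big)(f-f^{\rm out})(y)\,dy\\
&-\kappa\nabla_x^\perp G(x,X)\int f^{\rm out}.
\end{align*}
By \eqref{Gder}, \eqref{moments} and \eqref{outmass}, this is $\OO(m\delta^{-2}+\delta^2)=\OO(\delta^2)$. Taking the scalar product with $\nabla\Theta$ gives \eqref{Thetadot}.
\end{proof}

\subsection{Confinement of the support}

\begin{proposition}\label{confine}
For $t\in[0,T_*]$ we have $\supp f(t)\subset B_{\delta/2}(X(t))$.
\end{proposition}

\begin{proof}
We first show that very little mass reaches $\{\Theta\ge2\}$. Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$. Let $L=4\lceil M\rceil+20$, and for $0\le l\le L$ put
\[
\chi_l=\eta(L\Theta-l),\qquad \mu_l(t)=\int\chi_lf .
\]
The function $\chi_l$ vanishes near $X$ and equals one near $|\xi|=\delta$. It is $\OO(\delta^{-2})$ in $C^2$. For $l\ge1$ its derivatives vanish outside the set
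\[
S_l=\{l\le L\Theta\le l+1\}.
\]
On $S_l$ we have $\chi_{l-1}=1$ and $f=f^{\rm out}$. By \eqref{Thetadot} and \eqref{sym},
\[
\dot\mu_l=-\frac\kappa2\iint\DD_{\nabla^\perp\chi_l}G\;f^{\rm out}(x)f^{\rm out}(y)\,dxdy+\OO(\delta\mu_{l-1}).
\]
The integrand vanishes unless $x$ or $y$ lies in $S_l$. By \eqref{DGbound}, Lemma \ref{rough}(1) and \eqref{outmass}, the double integral is $\OO(\delta^{-2}\cdot\delta^3\mu_{l-1})$. Thus $\dot\mu_l=\OO(\delta\mu_{l-1})$, uniformly in $l$.

Since $\mu_l(0)=0$ and $T_*\le M$, we get $\sup\mu_l\le\delta^{1/2}\sup\mu_{l-1}$. Also $\mu_0\le1$. Recalling that $\ve\ge e^{-M}$, we conclude that
\begin{equation}\label{tail}
\int_{\{\Theta\ge2\}}f\le\delta^{L/2}\le\delta^{2M+10}\le\ve^2\delta^{10}.
\end{equation}

Now let $3\le\Theta(t,x)\le4$, and split $f^{\rm out}$ into two parts. If $\Theta(t,y)<2$, the gradient bound in Lemma \ref{theta} gives $|x-y|^{-1}=\OO(\delta^{-1})$. So, by \eqref{outmass}, the part in $\{\Theta<2\}$ contributes $\OO(\delta^2)$ to $\nabla Gf^{\rm out}(x)$. For the other part we use
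\[
\int\frac{\tilde f(y)}{|x-y|}\,dy\le C\|\tilde f\|_{L^\infty}^{1/2}\|\tilde f\|_{L^1}^{1/2}.
\]
By \eqref{tail} and $f\le M\ve^{-2}$, its contribution is $\OO(\delta^5)$.

Therefore \eqref{Thetadot} gives $(\partial_t+u\cdot\nabla)\Theta=\OO(\delta)$ on $\{3\le\Theta\le4\}$. A particle cannot cross this layer in time $M$. The particles of $\supp f(0)$ start within $3\delta^4$ of $X(0)$, so they never reach $\{\Theta\ge4\}$. Hence they stay in $\{|\xi|\le C\delta/M\}$.
\end{proof}

\textbf{Proof of Theorem \ref{thm0}.}
By Proposition \ref{confine}, the last condition in \eqref{boot} continues to hold for a short time after $T_*$. So if $T_*<M$, one of the first two conditions is saturated at $T_*$. Statement (1) follows from Proposition \ref{confine} and \eqref{E1}, and (3) is part of \eqref{boot}.

By \eqref{Gder}, \eqref{moments} and \eqref{E1}, for $i\ne j$,
\[
\nabla(Gf_i)(X_j)=\nabla_xG(X_j,X_i)+\OO(\delta^4),\qquad \iint Gf_if_j=G(X_i,X_j)+\OO(\delta^4).
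\]
Together with \eqref{selfE}, \eqref{E1} and \eqref{E2}, these give (2). \qed

\section{The finite-dimensional system with many filaments}

Let $(\omega,\nu)$ be as in Theorem \ref{thmA}, with initial values $(\omega_0,\nu_0)$. From now on constants may depend on this solution and on $T$. Fix a compact set $\Omega'\subset\Omega$ whose interior contains $\supp\omega(t)$ for all $t\in[0,T]$.

Let $Y(t,\alpha)$ be the flow of $U$. It is smooth and bi-Lipschitz in $\alpha$ on a neighbourhood of $\supp\omega_0$. Put $\KK=\nabla_x^\perp G$. By \eqref{limit}, $\omega(t)$ is the image of the measure $\omega_0$ under $Y(t,\cdot)$, and $\nu$ is constant along the flow. Since $|\bz|=2\pi a$, for $\alpha\in\supp\omega_0$ we have
\begin{equation}\label{Yeq}
\partial_tY(t,\alpha)=\int\KK\big(Y(t,\alpha),Y(t,\alpha')\big)\omega_0(\alpha')\,d\alpha'+2\pi\nu_0(\alpha)\nabla^\perp a(Y(t,\alpha)).
\end{equation}

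For large $n$, let $\alpha_j=j/n$ for $j\in\Z^2$, and let $I_n=\{j:\omega_0(\alpha_j)\ge n^{-2}\}$. For $j\in I_n$ we choose
\begin{equation}\label{lattice}
\kappa_j=\frac{\omega_0(\alpha_j)}{n^2},\qquad \ve_j=\exp\Big(-\frac{4\pi\nu_0(\alpha_j)}{\kappa_j}\Big),\qquad \omega_n(0)=\sum_{j\in I_n}\kappa_jf_{\ve_j,\alpha_j},
\end{equation}
with the cores \eqref{profile}. The numbers $\Lambda_j=\Lambda(f_{\ve_j,\alpha_j})$ satisfy
\begin{equation}\label{tension}
\kappa_j\Lambda_j=4\pi\nu_0(\alpha_j)+O(n^{-2}).
\end{equation}
We write $Y_j=Y(t,\alpha_j)$ and $\mathbf Y=(Y_j)_{j\in I_n}$, and define $V$ by \eqref{Vj}. Note that $|Y_i-Y_j|\ge c|\alpha_i-\alpha_j|$.

\begin{lemma}\label{consistent}
For $i\in I_n$ we have $|\dot Y_i-V_i(\mathbf Y)|\le Cn^{-2}(\ln n)^2$.
\end{lemma}

\begin{proof}
By \eqref{tension}, the self-induction terms in \eqref{Vj} and \eqref{Yeq} differ by $O(n^{-2})$. Adding the nodes $j\notin I_n$ to the sum in \eqref{Vj} changes it by at most $Cn^{-4}\sum|\alpha_j-\alpha_i|^{-1}\le Cn^{-2}$, the sum being over a bounded region. So it suffices to compare $\int W$ with $n^{-2}\sum_{j\ne0}W(j/n)$, where
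\[
W(\beta)=\KK\big(Y_i,Y(t,\alpha_i+\beta)\big)\,\omega_0(\alpha_i+\beta).
\]

By Lemma \ref{green}, $W=\chi W_0+W_1$. Here $\chi$ is a radial cutoff equal to one near the origin, and $W_0$ is odd and homogeneous of degree $-1$. The remainder $W_1$ has bounded support and satisfies
\[
|\nabla^kW_1(\beta)|\le C|\beta|^{-k}\big(1+\big|\ln|\beta|\big|\big),\qquad k\le2 .
\]
Both the integral and the sum of $\chi W_0$ vanish, by oddness. The integral of $W_1$ over the central lattice cell is $O(n^{-2}\ln n)$. On the cell centered at $j/n\ne0$, the midpoint rule has error $O(n^{-2}|j|^{-2}\ln n)$. Summing over $|j|\le Cn$ gives the result.
\end{proof}

For $\mathbf e=(\mathbf e_j)_{j\in I_n}$, put $\|\mathbf e\|=\big(n^{-2}\sum_j|\mathbf e_j|^4\big)^{1/4}$. Then $\max_j|\mathbf e_j|\le n^{1/2}\|\mathbf e\|$.

\begin{lemma}\label{stable}
There is $c_1>0$ such that $\|V(\mathbf Y+\mathbf e)-V(\mathbf Y)\|\le C\|\mathbf e\|$ whenever $\max_j|\mathbf e_j|\le c_1/n$.
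\end{lemma}

\begin{proof}
Let $k_x(\xi)=-a(x)(g(x)\xi)^\perp/|\xi|_x^2$. By Lemma \ref{green}, both $\nabla_x\KK$ and $-\nabla_y\KK$ equal $(\nabla k_x)(x-y)+O(|x-y|^{-1})$. Also $|\nabla^2\KK|\le C|x-y|^{-3}$. Put
\[
\Gamma_i(\beta)=(\nabla k_{Y_i})\big(\nabla_\alpha Y(t,\alpha_i)\beta\big),\qquad \beta_{ij}=\alpha_i-\alpha_j .
\]
The entries of $\Gamma_i$ are linear combinations of first derivatives of a function that is homogeneous of degree $-1$. So they are homogeneous of degree $-2$ and have zero mean on circles.

For small $c_1$, the points $Y_j+\theta\mathbf e_j$, $0\le\theta\le1$, keep mutual distances at least $c|\beta_{ij}|$. Taylor's formula gives
\begin{gather*}
V_i(\mathbf Y+\mathbf e)-V_i(\mathbf Y)=\sum_{j\ne i}\kappa_j\Gamma_i(\beta_{ij})(\mathbf e_i-\mathbf e_j)+R_i,\\
|R_i|\le C|\mathbf e_i|+\frac C{n^2}\sum_{j\ne i}\Big(\frac1{|\beta_{ij}|}+\frac1{n|\beta_{ij}|^3}\Big)\big(|\mathbf e_i|+|\mathbf e_j|\big).
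\end{gather*}
By Young's inequality, $\|R\|\le C\|\mathbf e\|$. Since $\kappa_j\Gamma_i(\beta_{ij})=\omega_0(\alpha_j)\Gamma_i(i-j)$, the terms with $\mathbf e_j$ are bounded by the first part of Lemma \ref{CZ}.

It remains to show that $\sum_{j\ne i}\kappa_j\Gamma_i(\beta_{ij})$ is bounded. Adding the nodes outside $I_n$ changes it by $O(n^{-2}\ln n)$. Next write $\omega_0(\alpha_j)=\omega_0(\alpha_i)\chi(\beta_{ij})+O(|\beta_{ij}|)$, where the error vanishes outside a bounded region. The error contributes $O(1)$. The main term contributes $O(1)$ by the second part of Lemma \ref{CZ}.
\end{proof}

\begin{proposition}\label{meanfield}
Let $n$ be large, and let $X$ be a $C^1$ curve on $[0,T']$, $T'\le T$. Suppose that $|X_j(0)-\alpha_j|\le n^{-2}$ and $|\dot X_j-V_j(X)|\le n^{-2}$ for all $j\in I_n$. Then
\begin{equation}\label{close}
\max_j|X_j(t)-Y_j(t)|\le Cn^{-3/2}(\ln n)^2,\qquad 0\le t\le T' .
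\end{equation}
\end{proposition}

\begin{proof}
Let $\mathbf e=X-\mathbf Y$. As long as $\max_j|\mathbf e_j|\le c_1/n$, Lemmas \ref{consistent} and \ref{stable} give
\[
\|\dot{\mathbf e}\|\le C\|\mathbf e\|+Cn^{-2}(\ln n)^2 .
\]
By Gronwall's lemma, $\|\mathbf e\|\le Cn^{-2}(\ln n)^2$, and \eqref{close} follows. The right-hand side of \eqref{close} is $o(1/n)$, so the restriction on $\mathbf e$ is never reached.
\end{proof}

\section{Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}

\textbf{Proof of Theorem \ref{thmA}.}
Let $\omega_n$ be the solution of \eqref{2D} with the data \eqref{lattice}. Since $\nu_0\ge c_0\omega_0$, we have
\[
\#I_n\le Cn^2,\qquad n^{-4}\le\kappa_j\le Cn^{-2},\qquad 4\pi c_0n^2\le|\ln\ve_j|\le Cn^4 .
\]
For large $n$, Theorem \ref{thm0} therefore applies with $M=n^5$ and $\delta=e^{-\pi c_0n^2/2}$. Its curves satisfy the hypotheses of Proposition \ref{meanfield} on $[0,\min(T,T_*)]$.

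By \eqref{close}, on this interval the $X_j$ lie in the interior of $\Omega'$, and
\begin{equation}\label{sep}
|X_i-X_j|\ge c|\alpha_i-\alpha_j|\ge c/n>1/M\qquad(i\ne j).
\end{equation}
The last assertion of Theorem \ref{thm0} then forces $T_*>T$. This proves (1).

For a continuous function $\varphi$,
\[
\int\varphi\,\omega_n(t)=\sum_j\kappa_j\varphi(Y_j)+o(1)\longrightarrow\int\varphi(Y(t,\alpha))\,\omega_0(\alpha)\,d\alpha=\int\varphi\,\omega(t).
\]

We turn to the energy. By Theorem \ref{thm0}(2), $\int\psi_n\omega_n=H(X)+o(1)$. By \eqref{sep}, $|G(X_i,X_j)|\le C(1+|\ln|\alpha_i-\alpha_j||)$. Hence the pairs with $|\alpha_i-\alpha_j|\le\rho$ contribute $O(\rho^2|\ln\rho|)$ to the first sum in \eqref{ham}, uniformly in $n$. The remaining pairs form a Riemann sum. So the first sum tends to $\int\psi\omega$. By \eqref{tension}, the second sum tends to $4\pi\int\nu a\omega$. Thus
\[
\int_\Omega\psi_n\omega_n\longrightarrow\int_\Omega\psi\omega+2\int_\Omega\nu\omega|\bz| .
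\]
By \eqref{fields}, $|\bv|^2=K\nabla\psi\cdot\nabla\psi$ and $|\bw|=\omega|\bz|$. Integration over $D_0$ is integration over $\Omega$ times a constant. This gives (3).

In particular $\bv_n(t)$ is bounded in $L^2(D_0)$. Since $\psi_n(t)\to\psi(t)$ in distributions, we get $\bv_n(t)\rightharpoonup\bv(t)$, which completes the proof of (2). \qed

\medskip
\textbf{Proof of Theorem \ref{thmB}.}
Take a constant $\nu>0$, and let $\omega$ be the smooth solution of \eqref{limit} with data $\omega_0$ on some interval $[0,T]$. Let $\bv_n$ be given by Theorem \ref{thmA}. The energy of $\bv_n$ is conserved and bounded, and $\|\bw_n(t)\|_{L^1}\le C\sum_j\kappa_j\le C$.

Suppose that the limit $\bv$ solved \eqref{euler} on $(0,T)$. Then $\omega$ would solve both \eqref{2D} and \eqref{limit}. Hence $\nabla^\perp|\bz|\cdot\nabla\omega=0$ on $(0,T)$, and by continuity also at $t=0$. In Case 1 this means that $\omega_0$ is radial. In Case 2 it means that $\partial_z\omega_0=0$, so that $\omega_0=0$. Both conclusions contradict the hypotheses. \qed

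\medskip
\textbf{Proof of Theorem \ref{thmC}.}
Put $\lambda=|\ln\ve|$. We apply Theorem \ref{thm0} with $\delta=\ve^{1/5}$, $M=\delta^{-1/\gamma}$ and $\Omega'=\overline{B_{R^*/2}(0)}$. The first two conditions in \eqref{core} give $\Lambda_j=\lambda+O(1)$. Near the origin,
\[
2\pi a(x)=1+\frac{|x|^2}{2h^2}+O(|x|^4),\qquad g(x)=I+O(|x|^2).
\]

(1) Put $\tilde Z_j(\tau)=\lambda^{1/2}X_j(\tau/\lambda)$. Suppose that the $\tilde Z_j$ are bounded and bounded away from each other. Then Theorem \ref{thm0}(2) and Lemma \ref{green} give
\[
\frac{d\tilde Z_j}{d\tau}=\frac{\kappa_j}{4\pi h^2}\tilde Z_j^\perp-\sum_{i\ne j}\frac{\kappa_i}{2\pi}\frac{(\tilde Z_j-\tilde Z_i)^\perp}{|\tilde Z_j-\tilde Z_i|^2}+O(\lambda^{-1/2}\ln\lambda).
\]
In complex notation $\xi^\perp=-\mathbf i\xi$, so the main terms are those of \eqref{kmd}. By Gronwall's lemma, $\tilde Z-Z=O(\lambda^{-1/2}\ln\lambda)$ for $\tau\le\min(\tau_0,\lambda T_*)$. In particular the bounds that we assumed persist, and $T_*>\tau_0/\lambda$.

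(2) The functions $G$, $a$ and $b$ are invariant under rotations. Hence the field $V$ conserves both $H$ and $\sum_j\kappa_j|X_j|^2$. By Theorem \ref{thm0}(2), each of these quantities changes by at most $\delta^2$ on $[0,T_*]$. Since the $\kappa_j$ are positive, the second gives $|X_j|\le C\lambda^{-1/2}$. Therefore $\Lambda_ja(X_j)=\Lambda_ja(0)+O(1)$.

The function $A$ of Lemma \ref{green} is symmetric and $\nabla a(0)=0$, so $A(X_i,X_j)=\frac1{2\pi}+O(\lambda^{-1})$. As $|X_i-X_j|\ge1/M\ge\ve$, it follows that
\[
G(X_i,X_j)=-\frac1{2\pi}\ln|X_i-X_j|+O(1).
\]
The approximate conservation of $H$ now yields
\[
\sum_{i\ne j}\kappa_i\kappa_j\ln\frac1{\lambda^{1/2}|X_i-X_j|}\le C .
\]
Each term is bounded below, and therefore each term is bounded above. So $|X_i-X_j|\ge C^{-1}\lambda^{-1/2}$. The last assertion of Theorem \ref{thm0} gives $T_*=M=\ve^{-1/(5\gamma)}$. \qed

\section{Appendix: two auxiliary results}

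We first recall Hadamard's construction; see also \cite[\S17.4]{Hor}.

\begin{proof}[Proof of Lemma \ref{green}]
Let $q(x,y)$ be the squared distance for the metric $g$. It is smooth near the diagonal. By Taylor's formula it has the stated form, and we may symmetrize $Q$.

Let $\varrho=\sqrt{\det K}$. Since $\det g=1$, we have $\dv(K\nabla\cdot)=\varrho\,\mathcal P$, where $\mathcal P=\Delta_g+\langle\nabla\ln\varrho,\nabla\cdot\rangle_g$. All operators act in $x$. Let $\mathcal R=\frac12\langle\nabla q,\nabla\cdot\rangle_g$, which is the radial field in normal coordinates at $y$. Let $w=\frac14(\mathcal Pq-4)$, which is smooth and vanishes at $x=y$. Using $|\nabla q|_g^2=4q$, we get for a smooth function $A$
\begin{align*}
\mathcal P(A\ln q)&=4\pi A(y,y)\delta_y+(\mathcal PA)\ln q+4q^{-1}(\mathcal R+w)A,\\
\mathcal P(Aq^k)&=(\mathcal PA)q^k+4kq^{k-1}(\mathcal R+w+k)A .
\end{align*}
Integrating along geodesics from $y$, we find smooth functions $A_0,\dots,A_4$ with
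\[
(\mathcal R+w)A_0=0,\qquad A_0(y,y)=a(y),\qquad 4k(\mathcal R+w+k)A_k=-\mathcal PA_{k-1}\quad(1\le k\le4).
\]
Put $A=\sum_{k\le4}A_kq^k$. Then $\mathcal PA=(\mathcal PA_4)q^4$, and $q^{-1}(\mathcal R+w)A$ is smooth.

Since $2\pi\varrho a=1$, the function $B=G+\frac12A\ln q$ satisfies $\dv(K\nabla_xB)\in C^7$, jointly in $(x,y)$. It is smooth off the diagonal. Schauder estimates on a fixed small disc, with $y$ as a parameter, give $B\in C^6$ jointly. As $G$ and $q$ are symmetric, we may replace $A$ and $B$ by their symmetric parts. Finally, letting $y\to x$ gives $B(x,x)=b(x)$.
\end{proof}

The second result is a discrete form of the Calder\'on--Zygmund theorem.

\begin{lemma}\label{CZ}
Let $\Gamma_i$, $i\in\Z^2$, be homogeneous of degree $-2$ on $\R^2\setminus\{0\}$. Assume that they have zero mean on the unit circle and are uniformly bounded in $C^4$ there. Then the map
\[
(\mathbf e_j)\mapsto\Big(\sum_{j\ne i}\Gamma_i(i-j)\mathbf e_j\Big)_i
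\]
is bounded on $\ell^4(\Z^2)$. Moreover, for radial $\chi\in C_c^\infty(\R^2)$, the sums $\sum_{j\ne0}\chi(j/n)\Gamma_i(j)$ are bounded uniformly in $i$ and $n$.
\end{lemma}

\begin{proof}
In polar coordinates, $\Gamma_i(\beta)=\sum_{l\ne0}c_{il}\,e^{\mathbf il\theta}|\beta|^{-2}$ with $|c_{il}|\le C|l|^{-4}$. Convolution with $e^{\mathbf il\theta}|\beta|^{-2}\mathbf 1_{\{|\beta|>1\}}$ has norm at most $C|l|$ on $L^4(\R^2)$ \cite[Chapter II]{St}. Apply it to the step function equal to $\mathbf e_j$ on the unit cell centered at $j$. On the cell centered at $i$, the result differs from the corresponding discrete sum by at most
\[
C|l|\sum_j(1+|i-j|)^{-3}|\mathbf e_j| .
\]
So the discrete operator with kernel $e^{\mathbf il\theta}|j|^{-2}$ has norm at most $C|l|$ on $\ell^4$. Summing over $l$ gives the first claim.

For the second claim, the integral of $\chi(\beta/n)\Gamma_i(\beta)$ over $\{|\beta|>1\}$ vanishes. It differs from the sum by at most $C+C\sum_{0<|j|\le Cn}(|j|^{-3}+n^{-1}|j|^{-2})$, which is bounded.
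\end{proof}

\end{document}
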